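\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\lap}{\lessapprox}
\newcommand{\Step}[1]{\par\smallskip\noindent\textit{Step} #1.}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Maxwell--Schr\"odinger equations below the energy space]
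{Global Existence and Uniqueness for the Maxwell--Schr\"odinger Equations
below the Energy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three dimensional Maxwell--Schr\"odinger equations in the Coulomb gauge with data in
$H^s\oplus H^\sigma\oplus H^{\sigma-1}$. For $s=\sigma$ we prove local existence if $s>1/2$,
local well-posedness if $s>(\sqrt{13}-1)/4=0.651\ldots$, and global well-posedness for large data
if $s>3/4$. If $s>5/6$, all weak solutions are unique; this covers the solutions of finite energy.
The main tool is a trilinear estimate for the magnetic Schr\"odinger flow, proved by induction on scales.
\end{abstract}
\maketitle

\section{Introduction}

A nonrelativistic charged quantum particle coupled to its own classical electromagnetic field
is governed by the Maxwell--Schr\"odinger system. In the Coulomb gauge $\Div A=0$ it reads
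\begin{equation}\label{MS}
i\partial_tu=(-\Delta_A+\phi(u))u,\qquad \square A=PJ,
\end{equation}
and we call it (MS-C). Here $(u,A):\R^{1+3}\to\mathbb{C}\times\R^3$, $\nabla_A=\nabla-iA$,
$\Delta_A=\nabla_A^2$, $\phi(u)=(-\Delta)^{-1}|u|^2$, $J=J(u)=2\im\bar u\nabla_Au$, and $P$ is the
Helmholtz projection. The charge $\|u\|_2^2$ and the energy
$\|\nabla_Au\|_2^2+\frac12(\|\nabla\phi\|_2^2+\|\partial_tA\|_2^2+\|\nabla A\|_2^2)$ are formally conserved.
We prescribe $(u,A,\partial_tA)$ at $t=0$ in
\[
X^{s,\sigma}=\{(u_0,A_0,A_1)\in H^s\oplus H^\sigma\oplus H^{\sigma-1};\ \Div A_0=\Div A_1=0\}.
\]
The energy space is $X^{1,1}$. For $s,\sigma>1/2$ all terms of \eqref{MS} are distributions,
and solutions are understood in that sense.

Local solutions of high regularity go back to Nakamitsu--Tsutsumi \cite{NT}.
Guo--Nakamitsu--Strauss \cite{GNS} found global weak solutions in $X^{1,1}$, without uniqueness.
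Nakamura--Wada \cite{NW05,NW07} obtained unique global solutions for a range of exponents with
$s\ge11/8$, $\sigma>1$. In particular, by \cite[Theorems 1.1, 1.2]{NW07}, data in $X^{m,m}$, $m\ge2$,
have a unique solution in $C([0,\infty);X^{m,m})$. We call data and solutions \emph{smooth} if this
holds for all $m$. Bejenaru--Tataru \cite{BT} proved that the solution map for smooth data extends
continuously to $X^{1,1}$, globally in time. They also remarked that their method gives local
well-posedness in $X^{s,1}$ for $s>3/4$ and local a priori bounds there for $s>1/2$.
For later work on the system with a power nonlinearity see \cite{AMS}.

To our knowledge, three questions have remained open: whether the system can be solved for
$\sigma<1$, whether solutions of infinite energy are global, and whether the weak solutions of
\cite{GNS} are unique. We answer all three affirmatively. Put
\[
\cR=\bigl\{(s,\sigma);\ s>\tfrac12,\ \max\{s-\tfrac12,\tfrac{2s+1}4\}<\sigma<\min\{s+\tfrac32,2s+\tfrac12\}\bigr\}.
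\]
This set is open and convex, and contains the half line $s=\sigma>1/2$.

\begin{theorem}\label{thm:local}
Let $(s,\sigma)\in\cR$ and let $\mathcal{B}$ be an open ball in $X^{s,\sigma}$.
There is $T>0$ with the following properties.

\textup{(i)} For all data in $\mathcal{B}$, \textup{(MS-C)} has a solution with
$(u,A,\partial_tA)\in C([0,T];X^{s,\sigma})$.

\textup{(ii)} Assume in addition
\begin{equation}\label{uniq}
s>\frac12+\frac1{4(1+\sigma)}.
\end{equation}
Then the solution map for smooth data has a unique continuous extension
$\mathcal{B}\to C([0,T];X^{s,\sigma})$. Its values are solutions, and it is Lipschitz continuous
for the norms of $X^{0,1/2}$ and $C([0,T];X^{0,1/2})$.
\end{theorem}

\begin{theorem}\label{thm:global}
If $(s,\sigma)\in\cR$ and $s,\sigma>3/4$, then Theorem \textup{\ref{thm:local}} holds for every $T>0$.
\end{theorem}

\begin{theorem}\label{thm:weak}
Let $s>5/6$. Two solutions of \textup{(MS-C)} with $(u,A,\partial_tA)\in L^\infty(0,T;X^{s,s})$ and
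the same data coincide. In particular, weak solutions of finite energy are unique.
\end{theorem}

\begin{remark}
(1) Condition \eqref{uniq} is $s>5/8$ when $\sigma=1$, and $s>(\sqrt{13}-1)/4$ when $s=\sigma$.

(2) The scaling $(u,A)\mapsto\ell\,(u,A)(\ell^2t,\ell x)$ preserves the system
$i\partial_tu=-\Delta_Au$, $-\Delta A=PJ$ and the $\dot H^{1/2}$ norms. So the natural goal is global
well-posedness for all $s=\sigma>1/2$. We reach this threshold only for local existence.
Uniqueness for $1/2<s\le(\sqrt{13}-1)/4$ and global existence for $1/2<s\le3/4$ remain open,
and we do not claim that these two exponents are optimal.

(3) The region of \cite{NW07} also contains points outside $\cR$, mainly with $\sigma\le s-1/2$.
We add nothing there.
\end{remark}

As in \cite{BT}, we use $U^2$ spaces adapted to the magnetic flow, pass from short to long times by
a bootstrap, and estimate differences in $X^{0,1/2}$. We construct no parametrix.
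Instead we show that small translations and Galilei transforms act boundedly on the solution space.
This lets us localize rough solutions in phase space and run an induction on scales with the
Loomis--Whitney inequality, in the manner of Guth \cite{G} and Bejenaru \cite{B}; see \cite{BHHT} for
an earlier use of that inequality in a wave--Schr\"odinger system.
Where the potential is too strong for this, we subdivide time as Koch--Tzvetkov \cite{KT} and
\cite{NW07} do, and use that a fast particle meets a different part of the field in each subinterval.
Theorem \ref{thm:global} follows the almost conservation method of \cite{CKSTT}, which was applied to the
Maxwell--Klein--Gordon system in \cite{KRT}. Our smoothing operator is the resolvent of $\Delta_A$,
in the spirit of the covariant estimates of \cite{NW05}.

In \S2 we collect facts on function spaces. In \S3 we prove the estimates for the linear magnetic
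equation. Local solutions are constructed in \S4 and extended in \S5. In \S6 we estimate differences
and finish the proof of Theorem \ref{thm:local}. Theorem \ref{thm:weak} is proved in \S7.

We use the following notation. $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, $D=-i\nabla$ and
$\tau_yf=f(\cdot-y)$. For dyadic $\la\ge1$, $f_\la=P_\la f$ is the Littlewood--Paley piece with
frequencies in $\la/2\le|\xi|\le2\la$ (in $|\xi|\le2$ if $\la=1$). We write $\mu\ll\la$ for $\mu\le\la/32$.
Space-time norms and integrals $\iint$ are taken over $I\times\R^3$, where $I$ is the current time interval.
We put $\cL_Bu=i(B\cdot\nabla u+\Div(Bu))$, so that $-\Delta_A=-\Delta+\cL_A+|A|^2$.
Finally, $\chi$ is a fixed Schwartz function with $|\chi|\ge1$ on $[-2,2]^3$ and
$\operatorname{supp}\hat\chi\subset[-1,1]^3$.

\section{Preliminaries}

Let $\mathcal{H}$ be a Hilbert space and $I=[t_0,t_1)$. An atom is a step function $\sum1_{I_k}f_k$
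with disjoint intervals $I_k\subset I$ and $\sum\|f_k\|^2\le1$. Let $U^2$ be the corresponding atomic
space (see \cite{HHK}), and let $[f]=\sup(\sum\|f(s_{k+1})-f(s_k)\|^2)^{1/2}$, the supremum being over increasing
sequences. Clearly $\sup\|f(t)\|\le\|f\|_{U^2}$, $[f]\le2\|f\|_{U^2}$, and restriction to a subinterval
does not increase the norm.

\begin{lemma}\label{lem:U2}
\textup{(i)} $\|\sum1_{I_k}f_k\|_{U^2}^2\le\sum\|f_k\|_{U^2}^2$ for disjoint intervals $I_k$.

\textup{(ii)} If $f$ is absolutely continuous, $t_*\in I$ and $m\ge0$, then
$\|f\|_{U^2}\lesssim\|f(t_*)\|+m[f]+2^{-m/2}\|f'\|_{L^1}$.

\textup{(iii)} Let $F_\zeta$, $\zeta\in[-\pi,\pi]^3$, satisfy $\|F_\zeta\|_{U^2}\le1$ and
$|I|\,\|F_\zeta'\|_{L^\infty}\le K$, $K\ge2$. Then
$\sum_{j\in\Z^3}\|\int e^{ij\cdot\zeta}F_\zeta\,d\zeta\|_{U^2}^2\lesssim\log^2K$.
\end{lemma}

\begin{proof}
For (i), write each $f_k$ as a multiple of a convex combination of atoms and take the product of
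the weights. For (ii), cut $I$ into $2^l$ intervals carrying equal parts of $\|f'\|_{L^1}$, and let $f^l$
be the step function that freezes $f$ at their left endpoints. The values of $f^{l+1}-f^l$ are
increments of $f$ over disjoint intervals. Hence
$\|f^{l+1}-f^l\|_{U^2}\le\min\{[f],2^{-l/2}\|f'\|_{L^1}\}$, and we sum in $l$.
For (iii), apply (ii) with values in $L^2_\zeta(\mathcal{H})$, where $[F]\lesssim1$. Then use Parseval's identity and
$\sum_j\|f_j\|_{U^2}^2\le\|(f_j)\|^2_{U^2(\ell^2\mathcal{H})}$, which is obvious for atoms.
\end{proof}

A unitary evolution $U(t)$ on $L^2$ has the \emph{adapted space} with norm $\|U(t)^{-1}u(t)\|_{U^2}$.
We call $U(t)u_0$ an \emph{exact solution}. By (i) we have the following \emph{transference principle}:
a linear map that acts at each fixed time, with values in $L^2L^2$ or in an $\ell^2$ sum of adapted spaces,
is bounded as soon as it is bounded on exact solutions. For instance, multiplication by a scalar
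$\varphi(t)$ has norm $\lesssim\|\varphi\|_{L^\infty}+\|\varphi'\|_{L^1}$.
Since $[f]$ is the supremum of $|\int\langle f',g\rangle dt|$ over atoms $g$, a solution $u$ of the equation with
source $F$ satisfies, in the adapted norm,
\begin{equation}\label{duh}
\|u\|\lesssim\|u(t_*)\|_2+m\sup_{\|v\|\le1}\Bigl|\iint F\bar v\Bigr|+2^{-m/2}\|F\|_{L^1L^2},\qquad m\ge0.
\end{equation}

Let $W$ be the sum of the spaces adapted to $e^{\pm it\langle D\rangle}$. By transference and \eqref{duh} with
$m=0$, a multiplier $p(t,D)$ has norm $\lesssim\|p\|_\infty+|I|\,\|\partial_tp\|_\infty$ on $W$. Likewise,
boundedly overlapping frequency pieces of $b\in W$ are square summable in $W$.

\begin{lemma}\label{lem:W}\samepage
Let $\psi$ be a Schwartz function and $\Lambda$ a matrix with $|I|\,\|\Lambda^{-1}\|\lesssim1$. Then
$\sum_{j\in\Z^3}\|\psi(\Lambda^{-1}x-j)b\|_W^2\lesssim\|b\|_W^2$.
\end{lemma}

\begin{proof}
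Put $\psi_j=\psi(\Lambda^{-1}x-j)$. We have $\|[\langle D\rangle,e^{ik\cdot x}]\|_{L^2\to L^2}\le|k|$.
Writing $\psi$ as a Fourier integral and using Parseval's identity in $j$ gives
$\sum_j\|[\langle D\rangle,\psi_j]f\|_2^2\lesssim\|\Lambda^{-1}\|^2\|f\|_2^2$.
Now use \eqref{duh} with $m=0$ and transference.
\end{proof}

\begin{lemma}\label{lem:phi}
Write $\phi=\phi(u)$. Then $\|\phi\|_\infty+\|\nabla\phi\|_3\lesssim\|u\|_{\dot H^{1/2}}^2$, and
\begin{gather}
\|P_\la(\phi f)\|_2\lesssim\|u\|_{\dot H^{1/2}}^2\textstyle\sum_\mu\min\{1,\mu/\la\}\|f_\mu\|_2,\label{phi1}\\
\|\phi(u)u-\phi(u')u'\|_2\lesssim(\|u\|_{H^{1/2}}+\|u'\|_{H^{1/2}})^2\|u-u'\|_2.\label{phi2}
\end{gather}
If $s>1/2$ and $\|u_\mu\|_2\le K\mu^{-s}$ for all $\mu$, then
$\|[P_\la,\phi]u\|_2\lesssim K^3\la^{-s-\eta}$ for some $\eta>0$.
\end{lemma}

\begin{proof}
The first bound and \eqref{phi2} follow from the Hardy and Sobolev inequalities. In \eqref{phi1} with $\mu\ll\la$,
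only $\phi_{\simeq\la}$ contributes, and $\|\phi_{\simeq\la}\|_3\lesssim\la^{-1}\|\nabla\phi\|_3$.
In the last claim, $u\in L^p$ for some $p>3$, so $\phi$ is H\"older continuous. This handles
$[P_\la,\phi]u_{\gtrsim\la}$. The rest is $P_\la(\phi_{\simeq\la}u_{\ll\la})$. Here
$\|\phi_{\simeq\la}\|_2\lesssim\la^{-1}\|u\|_3\|u_{\gtrsim\la}\|_2$ and
$\|u_{\ll\la}\|_\infty\lesssim K\la^{3/p}$.
\end{proof}

\section{Linearized Schr\"odinger equations}

In this section $\epsilon>0$ is small and fixed, $\la$ is large depending on $\epsilon$, and
\[
R=\lceil\la^\epsilon\rceil,\qquad Z=R^{30},\qquad\rho=\la^{\epsilon^3}.
\]
We write $a\lap b$ if $a\lesssim\rho^Cb$ with an absolute $C$. The interval $I$ has length $T\le1$,
and time is measured from its left endpoint. The letter $\Pi$ stands for multipliers $\pi(D/\la)$, with real
$\pi\in C_0^\infty(\R^3\setminus0)$ taken from a fixed finite list. Let $\tilde P_\nu$ be a slightly
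enlarged Littlewood--Paley projection with $\tilde P_\nu P_\nu=P_\nu$. Put $S_1=\tilde P_1$ and
$S_\nu=\tilde P_\nu P$ for $\nu\ge2$.

\begin{definition}
A \emph{potential} is a family $\ba=(a^\nu)_{\nu\lesssim\la}$ of real vector fields in $W$, indexed by
dyadic $\nu$. Let $Y_\ba$ be the space adapted to
\[
i\partial_tu=(-\Delta+V)u,\qquad V=\textstyle\sum_\nu V_\nu,\quad V_\nu=\Pi\,\cL_{S_\nu a^\nu}\Pi,
\]
with one and the same $\Pi$ throughout. Given a parameter $n\ge1$, put $\alpha_\nu=\|a^\nu\|_W$ and
\[
e(\ba)=Tn^3+\la\sum_\nu\nu\min\{1,\nu/n\}^3\min\{1,\la T\nu\}\,\alpha_\nu^2.
\]
We call $\ba$ \emph{admissible} if $\sum\nu\alpha_\nu\lesssim\la^{1/2}/Z$ and $e(\ba)\lesssim\la/Z$.
\end{definition}

For admissible $\ba$ we have $\|\sum S_\nu a^\nu\|_\infty\lesssim\la$, so $V$ is self-adjoint with norm
$\lesssim\la^2$. The size $e$ does not increase when $I$ shrinks. A cutoff $\tilde\Pi$ equal to $1$ on the
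supports of all the $\Pi$ commutes with $V$. Moreover $\tau_y$ maps $Y_\ba$ isometrically onto $Y_{\tau_y\ba}$.
Since $\Pi u$ and $\la^{-1}\nabla\Pi u$ are averages of translates of $\tilde\Pi u$, the estimates below for
frequency localized $u$ also apply to them. Define
\[
\cT_\nu(b,u,v)=\iint(\cL_{S_\nu b}\Pi u)\,\overline{\Pi v}.
\]

\begin{proposition}\label{prop:lin}
Let $\ba,\ba'$ be admissible and $e=e(\ba)+e(\ba')$. Let $u\in Y_\ba$, $v\in Y_{\ba'}$ and $b\in W$
have norm at most $1$.

\textup{(i)} Let $u$ have frequencies in $|\xi|\simeq\la$, and let $b$ or $u$ have frequencies in a ball of
radius $\nu>0$. Then $\|bu\|_{L^2L^2}\lap\nu\la^{-1/2}$.

\textup{(ii)} For dyadic $\nu\lesssim\la$, $|\cT_\nu(b,u,v)|\le R^4\la^{1/2}(1+Ze/\nu)^{1/2}$.
\end{proposition}

By (i) and by Bernstein's inequality respectively,
\begin{equation}\label{low}
|\cT_\nu|\lap\la^{1/2}\nu T^{1/2},\qquad|\cT_\nu|\lesssim\la T\nu^{3/2}.
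\end{equation}
This gives (ii) for $\nu=1$. For $\nu\ge2$, let $\xi_1,\xi_2$ be the frequencies of $u,v$ and $\eta=\xi_2-\xi_1$.
Because of the projection $P$, the symbol of $\cT_\nu$ is $|\eta|^{-2}\eta\times(\xi_1\times\xi_2)$ times smooth cutoffs.
We localize smoothly to $|\xi_1\times\xi_2|\simeq\la h$, or to $|\xi_1\times\xi_2|\lesssim\la$ when $h=1$, and write
\[
\cT_\nu=\sum_{1\le h\lesssim\nu}\frac{\la h}\nu\,\cT_{\nu,h}\qquad(h\text{ dyadic}).
\]
The symbol $m$ of $\cT_{\nu,h}$ satisfies $|\partial^\beta m|\lesssim h^{-|\beta|}$. On its support, each of
$\xi_1,\xi_2$ confines the other to a tube of width $O(h)$ and length $O(\nu)$.
Let $\cN$ be the norm of $(\la h/\nu)^{1/2}\cT_{\nu,h}$ on $W\times Y_\ba\times Y_{\ba'}$.

Cut the frequencies into cubes $c$ of side $r\le h$. On a pair of cubes the kernel of $m$ has bounded $L^1$ norm, and
only the piece $b_{c'-c}$ of $b$ with frequencies near $c'-c$ contributes. Each cube has $O((h/r)^3\nu/h)$ partners.
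So Schur's test gives, for nonnegative sequences and the sum over interacting pairs,
\begin{equation}\label{schur}
\sum_{(c,c')}\beta_{c'-c}\,p_c\,q_{c'}\lesssim\bigl((h/r)^3\nu/h\bigr)^{1/2}
\|\beta\|_{\ell^2}\|p\|_{\ell^2}\|q\|_{\ell^2}.
\end{equation}
Taking $r=h$ and using Bernstein's inequality at fixed time, we find
\begin{equation}\label{triv}
\cN^2\lesssim\la T^2h^3\lesssim(\la Th)^2.
\end{equation}

We shall prove the following statement by induction on $j\le3/\epsilon$, with an absolute constant $C_0$.

\smallskip\noindent
$(H_j)$\quad\emph{If $T\le R^j\la^{-2}$, then \textup{(i)} holds, and}
\[
\cN^2\le R^5\quad\text{if }Ze\le h,\qquad
\cN^2\le\rho^{C_0(j+1)}R^6\,Ze/h\quad\text{if }Ze>h.
\]
For small $\epsilon$ this gives $\cN^2\le R^7(1+Ze/h)$, and summation in $h$ yields (ii).
The statement is asserted for all values of the implicit constants in the definition of admissibility.
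These constants will grow at each step, which is harmless as the number of steps is bounded.
$(H_0)$ follows from Bernstein's inequality and \eqref{triv}.
\emph{In Lemmas \ref{lem:cut}--\ref{lem:split} we assume $(H_{j-1})$ and $T\le R^j\la^{-2}$.}

\begin{lemma}\label{lem:cut}
Let $\ba$ be admissible, $R^{-1}\le r\le\la$ and $e(\ba)\le R^2r/Z$. Write $Y=Y_\ba$.

\textup{(i)} For $p\in C_0^\infty(\R^3)$, $\sum_{c\in\Z^3}\|p(D/r-c)u\|_Y^2\lesssim\log^2\la\,\|u\|_Y^2$.

\textup{(ii)} If $u$ has frequencies in $|\xi-\xi_0|\lesssim r$ and
$\|\Lambda^{-1}\|\lesssim\min\{(rT)^{-1},T^{-1/2}\}$, then
\[
\sum_{l\in\Z^3}\|\chi(\Lambda^{-1}(x-2t\xi_0)-l)u\|_Y^2\lesssim\log^2\la\,\|u\|_Y^2.
\]
If $\ba=0$, no condition on $e$ is needed.
\end{lemma}

\begin{proof}
\Step{1} The operators $\Gamma=\Gamma_{y,k}=e^{i(k\cdot x-|k|^2t)}\tau_{y+2kt}$ commute with $i\partial_t+\Delta$.
Let $\kappa$ be the supremum of their norms on $Y$ over $|y|+T|k|\le R/r$, $|k|\le RT^{-1/2}$.
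It is finite because $V$ is bounded. We claim $\kappa\lesssim1$, which is clear if $\ba=0$.

Put $e=e(\ba)$ and cut $I$ into $R$ intervals. Then $(H_{j-1})$ gives Proposition \ref{prop:lin}(i) on $I$ with an extra
factor $R$. Together with \eqref{low}, it also bounds the norm of $\cT_\nu$ by a multiple of
\[
C_\nu=R^5\la^{1/2}\min\{1,\la T\nu\}^{1/2}\min\{\nu T^{1/2},(1+Ze/\nu)^{1/2}\}.
\]
Let $u$ be an exact solution and $v\in Y$, both of norm $1$. Then $\Gamma u$ has the source
$\sum(\Gamma V_\nu-V_\nu\Gamma)u$, which we test against $v$.
For $\nu>r/R$ we estimate the two terms separately. Since $\Gamma^{-1}$ is a unimodular multiple of $\Gamma_{-y,-k}$,
they contribute $O(\kappa\alpha_\nu C_\nu)$.

For $\nu\le r/R$ put $B=S_\nu a^\nu$, $B'=\tau_{y+2kt}B$ and $\Pi_k=\pi((D-k)/\la)$. Then
$\|B'-B\|_W\lesssim R\nu\alpha_\nu/r$, and
\[
\Gamma V_\nu-V_\nu\Gamma=\Pi\cL_{B'-B}\Pi\Gamma+(\Pi_k-\Pi)\Gamma\cL_B\Pi
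+2\Pi\Gamma(k\cdot B)\Pi+\Pi\cL_{B'}(\Pi_k-\Pi)\Gamma .
\]
The first term contributes $O(\kappa R\nu\alpha_\nu C_\nu/r)$. For the others we use
$\|\Pi_k-\Pi\|\lesssim|k|/\la$ and the $L^2L^2$ bounds for $\cL_B\Pi u$, $B\Pi u$ and $\cL_{B'}\Pi v$.
Their total contribution is $\lap|k|T^{1/2}R\la^{-1/2}\sum\nu\alpha_\nu\lesssim R^2/Z$.

Finally, by the definition of $e$,
\[
\min\{1,R\nu/r\}\,\alpha_\nu C_\nu\lesssim
\begin{cases}R^6(Tn^3e)^{1/2}/r\le R^6e/r,&\nu\le n,\\
R^6\bigl((e/r)^{1/2}+Z^{1/2}e/r\bigr),&\nu>n.\end{cases}
\]
Both bounds are $O(R^{-7})$. Thus \eqref{duh} with $m\simeq\log\la$ and transference give
$\kappa\le C+\kappa/2$.

\Step{2} Every translation has norm $\lesssim1+\|V\|\lesssim\la^2$ on $Y$. By Step 1, therefore,
$\tau_{y/r}$ has norm $\lesssim\langle y\rangle^{2/\epsilon}$. Write $p(\xi)=\int\check p(y)e^{-iy\cdot\xi}dy$, so that
$p(D/r-c)=\int\check p(y)e^{ic\cdot y}\tau_{y/r}\,dy$. For an exact solution, apply Lemma \ref{lem:U2}(iii) on each
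period cell in $y$ and sum over the cells. Transference gives (i).

\Step{3} Choose $p$ with $p((D-\xi_0)/r)u=u$. For $|k|\lesssim\|\Lambda^{-1}\|$ we have
\[
M_k:=e^{ik\cdot(x-2t\xi_0)}p\Bigl(\frac{D-\xi_0}r\Bigr)
=\Gamma_{0,k}\int e^{it|k|^2}\check p(y+2rtk)\,e^{iy\cdot\xi_0/r}\tau_{y/r}\,dy.
\]
Since $T|k|^2+rT|k|\lesssim1$, the scalar factor and its variation in $t$ decay rapidly in $y$.
Hence $M_k$ is bounded on $Y$. If $M_k$ is applied to an exact solution of norm $1$, the source is $O(T^{-1}+\la^2)$ in $L^2$.
The functions in (ii) are, up to a constant, the Fourier coefficients of $\zeta\mapsto\hat\chi(\zeta)M_ku$ with
$k={}^t\!\Lambda^{-1}\zeta$. So Lemma \ref{lem:U2}(iii) and transference give (ii).
\end{proof}

\begin{lemma}\label{lem:bil}
Proposition \textup{\ref{prop:lin}(i)} holds on $I$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:cut} applies with $r=\la/\rho$. At the cost of a factor $\lap1$, we may assume that $u$ has
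frequencies in $|\xi-\xi_1|\lesssim r$, where $|\xi_1|\simeq\la$. Then we may also assume $\nu\lesssim r$.
If $T\le\rho^3/(\la\nu)$, Bernstein's inequality gives the bound $T^{1/2}\nu^{3/2}\lap\nu\la^{-1/2}$.

Otherwise put $\ell=\la T/\rho$, so that $\ell\ge\max\{rT,T^{1/2},\rho^2/\nu\}$, and set
\[
u^l=\chi\bigl((x-2t\xi_1)/\ell-l\bigr)u,\qquad b^{l'}=\chi(x/\ell-l')\,b.
\]
The norms of these pieces are square summable up to a logarithm, by Lemmas \ref{lem:cut} and \ref{lem:W}.
At each point $(t,x)$ we have $|bu|\le|b^{l'}u^l|$ for some pair with $|2t\xi_1/\ell+l-l'|\le4$.
For a given pair, this confines $t$ to an interval $I_{ll'}$ of length $O(T/\rho)$. Thus
\[
\|bu\|_{L^2L^2}^2\le\sum_{l,l'}\|b^{l'}u^l\|_{L^2(I_{ll'};L^2)}^2 .
\]
The frequency supports have grown by only $O(\nu/\rho^2)$. We have therefore reduced $T$ to $O(T/\rho)$ with a logarithmic
loss. After $O(\epsilon^{-3})$ repetitions we reach the first case.
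\end{proof}

\begin{lemma}\label{lem:LW}
If $Ze\le h$, then $\cN^2\le R^5$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:cut} applies with $r=h/R$. In view of its part (i) and \eqref{schur}, it suffices to prove
\begin{equation}\label{pair}
\iint|b||u||v|\lap R^{1/2}\la^{-1/2}\|b\|_W\|u\|_{Y_\ba}\|v\|_{Y_{\ba'}}
\end{equation}
when $u,v$ have frequencies within $O(r)$ of a point $(\xi_1,\xi_2)$ of the support of $m$. The translations coming from
the kernel of $m$ only translate the potentials. We then get $\cN^2\lap R^4$.

If $T\le R^3h^{-2}$, Lemma \ref{lem:bil} gives the constant $T^{1/2}r\la^{-1/2}\le R^{1/2}\la^{-1/2}$, as required.
Otherwise $h>R$ and $|\xi_1\times\xi_2|\simeq\la h$. Cut $I$ into intervals $I_k=[kT',(k+1)T')$ with $T'=T/R$.
Let $\omega$ be a unit vector normal to $\xi_1,\xi_2$, and let $\Lambda$ have the columns $2T'\xi_1$, $2T'\xi_2$, $T'h\omega$.
Then $\|\Lambda^{-1}\|\lesssim(rT)^{-1}\le\min\{T^{-1/2},T^{-1},r/R\}$. Put
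\[
b^l=\chi(\Lambda^{-1}x-l)b,\quad u^l=\chi(\Lambda^{-1}(x-2t\xi_1)-l)u,\quad
v^l=\chi(\Lambda^{-1}(x-2t\xi_2)-l)v,
\]
and denote their norms by $\beta(l),p(l),q(l)$. These are square summable up to logarithms.
For $t\in I_k$ and $\Lambda^{-1}x\in l+[0,1)^3$ we have $|buv|\le|b^l\,u^{l-(k,0,0)}v^{l-(0,k,0)}|$.
So the left side of \eqref{pair} is at most the best constant for intervals of length $T'$ times
\[
\sum_{k,l}\beta(l_1,l_2,l_3)\,p(l_1-k,l_2,l_3)\,q(l_1,l_2-k,l_3).
\]
Fix $l_3$ and use the variables $l_1$, $l_2$ and $l_1+l_2-k$. Each factor omits a different one of them.
The Loomis--Whitney inequality, followed by H\"older's inequality in $l_3$, bounds the sum by
$\|\beta\|_{\ell^2}\|p\|_{\ell^2}\|q\|_{\ell^2}$. The frequency supports have grown by $O(r/R)$.
After $O(1/\epsilon)$ repetitions we reach the first case.
\end{proof}

\begin{lemma}\label{lem:split}
If $Ze>h$, then $\cN^2\le\rho^{C_0(j+1)}R^6Ze/h$.
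\end{lemma}

\begin{proof}
By \eqref{triv} we may assume $\la Th>R^2$. Cut $I$ into $R$ equal intervals $I_k$, and $\R^3$ into cubes $Q$ of side
$\ell=\la T/R>R/h$. Let $\chi_Q$ be a smooth partition of unity with $\chi_Q$ supported in $2Q$. Let $\chi_Q'$ equal $1$ on $4Q$
and be supported in $6Q$. We may replace $u,v$ by $\tilde\Pi u,\tilde\Pi v$, and we normalize $b,u,v$.

\Step{1} We localize the potentials. For each $\mu$, group the cubes $Q$ into a lattice of cubes $Q^*$ of side
$\ell_\mu\simeq\max\{\ell,\rho/\mu\}$. Let $\chi_{Q^*}''$ be a cutoff at this scale which equals $1$ on $10Q^*$.
Define $\ba^Q=(\chi''_{Q^*}a^\mu)_\mu$, where $Q^*\supset Q$ depends on $\mu$, and define $\ba'^Q$ likewise.
By Lemma \ref{lem:W} these are admissible on each $I_k$, and the sum of their sizes there is at most
\begin{equation}\label{eQ}
e_Q=\frac{2Tn^3}R+\la\sum_\mu\mu\min\{1,\mu/n\}^3\min\{1,\ell\mu\}
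\bigl(\|\chi''_{Q^*}a^\mu\|_W^2+\|\chi''_{Q^*}a'^\mu\|_W^2\bigr).
\end{equation}
The kernel of $S_\mu$ decays rapidly at scale $1/\mu$. Hence
$\sum_\mu S_\mu((1-\chi''_{Q^*})a^\mu)=O(\la^{-100})$ on $8Q$.

\Step{2} Put $m_Q(u)=\sum_k\|\chi_Q'u\|^2_{Y_{\ba^Q}(I_k)}$. We claim that, for any cube $Q^*$ of side $\ell^*\ge\ell$,
\begin{equation}\label{mass}
\sum_Qm_Q(u)\lesssim R,\qquad\sum_{Q\subset Q^*}m_Q(u)\lap\ell^*/\ell.
\end{equation}
By transference we may take $u=\tilde\Pi u$ to be an exact solution. Let $V^Q$ be the operator of $\ba^Q$.
For its equation, $\chi_Q'u$ has the source
\[
[\Delta,\chi'_Q]u+[\chi'_Q,V]u+(V-V^Q)\chi'_Qu .
\]
The kernels of $V$ and $V^Q$ are $O(\la^5\langle\la(x-y)\rangle^{-K})$ for all $K$, and $\la\ell\gtrsim R$.
Together with Step 1, this bounds the source in $L^2$ by $(\la/\ell)\|\omega_Qu\|_2$, where
$\omega_Q=(1+\operatorname{dist}(x,Q)/\ell)^{-10}$. Use \eqref{duh} on $I_k$ with $m=0$ and with $t_*$ nearly minimizing
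$\|\omega_Qu\|_2$. As $\la/\ell=R/T$, we obtain
\[
m_Q(u)\lesssim(\la/\ell)\|\omega_Qu\|_{L^2L^2}^2 .
\]
This proves the first claim. Next apply Lemma \ref{lem:bil} to a translate of $\chi(x/\ell^*)$, whose $W$ norm is
$O((\ell^*)^{3/2})$. It gives $\|u\|_{L^2(I\times Q^*)}^2\lap\ell^*/\la$ for every cube of side $\ell^*$, and the second
claim follows.

\Step{3} The kernel of $\cT_{\nu,h}$ decays rapidly at scale $1/h<\ell/R$. Up to an error $O(\la^{-100})$, the form is therefore the sum
over $Q$ and $k$ of $\cT_{\nu,h}(\chi_Qb,\chi_Q'u,\chi_Q'v)$ taken on $I_k$. We apply $(H_{j-1})$ to each term, and then
the Cauchy--Schwarz inequality in $k$ and in $Q$. Since $\sum\|\chi_Qb\|_W^2\lesssim1$,
\[
\cN^2\lesssim1+\sum_Q\bigl(R^5+\rho^{C_0j}R^6Ze_Q/h\bigr)m_Q(u)m_Q(v).
\]
By \eqref{mass}, $m_Q\lap1$. Hence the sum of $m_Q(u)m_Q(v)$ is $\lap R$ over all $Q$, and
$\lap\min\{R,\ell_\mu/\ell\}$ over $Q\subset Q^*$. Moreover
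\[
\min\{1,\ell\mu\}\min\{R,\ell_\mu/\ell\}\lesssim\rho\min\{1,\la T\mu\}.
\]
Thus \eqref{eQ} and Lemma \ref{lem:W} give $\sum_Qe_Qm_Q(u)m_Q(v)\lap e$. Since $Ze>h$, we conclude that
$\cN^2\lap\rho^{C_0j}R^6Ze/h$. This proves the lemma if $C_0$ is large.
\end{proof}

Lemmas \ref{lem:bil}--\ref{lem:split} prove $(H_j)$, and hence Proposition \ref{prop:lin}.
In particular Lemma \ref{lem:cut} holds for all $T\le1$. It remains to treat unequal frequencies.

\begin{lemma}\label{lem:hl}
Let $\mu\ll\la$, and let $v\in Y_\ba$, with $\ba$ admissible, have frequencies in $\la/2\le|\xi|\le2\la$.
Let $u$ have frequencies in $|\xi|\le2\mu$ and belong either to the space adapted to $e^{it\Delta}$ or, if its frequencies are
$\simeq\mu$, to the space of a potential admissible at frequency $\mu$. If $u,v$ have norm $1$, then
$\|uv\|_{L^2L^2}\lap\mu\la^{-1/2}$. In the second case, also
$|\iint bu\bar v|\lap\la^{-1/2}\|b\|_W$ whenever $b$ has frequencies $\lesssim\la$.
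\end{lemma}

\begin{proof}
For the first claim, cut the frequencies of $u$ into cubes of side $\mu^{1-\epsilon^3}\le\la/\rho$ by Lemma \ref{lem:cut}.
Repeat the proof of Lemma \ref{lem:bil} with $\nu=\mu$, using for $u$ cutoffs that move with velocity $2\xi_2$, where $\xi_2$ is
the center of its cube. The proof applies because $|\xi_1-\xi_2|\simeq\la$.

For the second claim let $\|b\|_W=1$, and extend all functions by zero outside $I$.
Exact solutions of norm $1$ satisfy $\|Vv\|_{L^2L^2}\lesssim\la$, by Proposition \ref{prop:lin}(i) and admissibility.
For an atom, treat separately the times within $|\sigma|$ of a jump. This shows that each of $f=e^{-it\Delta}u$, $e^{-it\Delta}v$, $b$ satisfies
\[
\|f(\cdot+\sigma)-f\|_{L^2(\R^{1+3})}^2\lesssim|\sigma|+\sigma^2\la^2 .
\]
So their parts with time frequency $\gtrsim\la^2$ are $O(\la^{-1})$ in $L^2$.

Let $q$ be a bump function equal to $1$ on $|\tau|\le1/100$ and supported in $|\tau|\le1/50$. Put
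$\Theta=q(D_t/\la^2)$ and $\Theta'=q(D_t/4\la^2)$. Then $(1-\Theta)b$, $(1-\Theta)u$ and $\Theta'v$ are $O(\la^{-1})$ in $L^2$.
Integrating over $\R^{1+3}$,
\[
\iint bu\bar v=\iint(1-\Theta)b\cdot u\bar v+\iint\Theta b\cdot(1-\Theta)u\cdot\bar v
+\iint\Theta b\cdot\Theta u\cdot\overline{\Theta'v}.
\]
The products $uv$, $\Theta b\cdot v$ and $\Theta b\cdot\Theta u$ are $\lap\la^{1/2}$ in $L^2$. This follows from the first claim and
Proposition \ref{prop:lin}(i), since $\Theta$ is an average of time translations and these preserve $W$.
\end{proof}

\section{Existence of local solutions}

Put $\sA=A-i\langle D\rangle^{-1}\partial_tA$. The Maxwell equation becomes
\begin{equation}\label{half}
\partial_t\sA=i\langle D\rangle\sA-i\langle D\rangle^{-1}(PJ+A).
\end{equation}
From now on $\alpha_\nu$ is the norm of $\sA_\nu$ in the space adapted to $e^{it\langle D\rangle}$. It controls
$\|A_\nu\|_W$ and $\nu^{-1}\|\partial_tA_\nu\|_W$. Let $\la_0$ be large and $I=[t_0,t_1)$ with $|I|\le\la_0^{-2}$. Put
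\[
\bar\la=\max\{\la,\la_0\},\qquad\theta_\la=\la/\bar\la .
\]
Our standing assumption is that, for a fixed $0<\delta<1/2$,
\begin{equation}\label{sub}
\nu\alpha_\nu\le\bar\nu^{1/2-\delta}\quad\text{for all }\nu.
\end{equation}
For $\la>\la_0$ let $Y_\la$ be the space of the potential $(A_\nu)_{\nu\ll\la}$, with $\Pi=1$ on $\la/4\le|\xi|\le4\la$.
For $\la\le\la_0$ let $Y_\la$ be adapted to $e^{it\Delta}$.
These potentials are admissible when $\epsilon$ is small. Indeed, with $\nu_1=(\la\la_0^2)^{1/3}$ and $n=\nu_1\la^{-\delta/6}$,
\[
e\lesssim\la^{1-\delta/2}+\la n^{-1}\nu_1^{1-2\delta}\lesssim\la^{1-\delta/2}.
\]

We now relax the meaning of $\lap$. It allows in each term a factor $\bar\Lambda^\epsilon$, where $\Lambda$ is the largest frequency in that
term, and $\epsilon$ is as small as we wish if $\la_0$ is large. Logarithms are included in this factor.
We apply \eqref{duh} separately to each dyadic piece of a nonlinearity, with $m$ a large multiple of $\log\bar\Lambda$. By
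Bernstein's inequality its last term is then negligible. So such pieces can be estimated by duality at the cost of $\lap$.
The letter $\eta$ denotes small positive numbers independent of $\epsilon$ and $\la_0$.

\begin{lemma}\label{lem:block}
Let $B,f,g$ have frequencies $\nu,\mu,\la$, with
$\|B\|_W=\theta_\mu\|f\|_{Y_\mu}=\theta_\la\|g\|_{Y_\la}=1$. The spaces $Y_\mu,Y_\la$ may come from different fields
satisfying \eqref{sub}. Then
\begin{equation}\label{b1}
\|Bg\|_{L^2L^2}\lap\min\{\nu,\la\}\la^{-1/2}.
\end{equation}
If $\Div B=0$, then $\mathcal{I}=|\iint B\cdot\nabla f\,\bar g|=|\iint B\cdot\nabla g\,\bar f|$ satisfies
\begin{align}
\mathcal{I}&\lap\gamma(\nu,\la):=\min\Bigl\{\frac{\la^{1/2}\nu}{\min\{\la,\la_0\}},\ \la\nu^{-1/2}\Bigr\}&&\text{if }\mu\simeq\la,\label{b2}\\
\mathcal{I}&\lap\mu\la^{-1/2}&&\text{if }\mu\ll\la.\label{b3}
\end{align}
If both fields also satisfy $\alpha_\nu\lesssim\nu^{-\sigma}$ with $1/2<\sigma<2$, then
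\begin{equation}\label{b4}
\mathcal{I}\lap\nu^{1/2}\la^{\frac12+\frac1{4(1+\sigma)}}\qquad\text{if }\mu\simeq\la.
\end{equation}
\end{lemma}

\begin{proof}
If $\la\lesssim\la_0$, everything follows from Bernstein's inequality and $|I|\le\la_0^{-2}$. Otherwise \eqref{b1} and \eqref{b2} follow from
Proposition \ref{prop:lin} and \eqref{low}. The bound \eqref{b3} is Lemma \ref{lem:hl}; for $\mu\le\la_0$ use its first claim and
$|I|^{1/2}\mu\le\theta_\mu$. For \eqref{b4} take instead $n=\la^{1/(2+2\sigma)}$. Then
$e\lesssim n^3+\la n^{1-2\sigma}\simeq n^3$, which is admissible because $\sigma>1/2$. Now use
$\min\{\nu,1+(n^3/\nu)^{1/2}\}\lesssim(\nu n)^{1/2}$.
\end{proof}

For general functions $f,g$ we write $x_\mu=\theta_\mu\|f_\mu\|_{Y_\mu}$ and $y_\mu=\theta_\mu\|g_\mu\|_{Y_\mu}$. We also put
\[
\|f\|_*=\sup_{\|b\|_W\le1}\|bf\|_{L^2L^2},\qquad\alpha_\la^*=\sum_{\nu\gtrsim\la}\alpha_\nu,\qquad
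\kappa_\la=\la^{-1/2}\sum_\nu\min\{\nu,\la\}\alpha_\nu .
\]
Averaging translates shows $\|f_{\ll\la}\|_*\lesssim\|f\|_*$. By \eqref{b1} and \eqref{sub},
\begin{equation}\label{kap}
\|f_\mu\|_*\lap\mu^{1/2}x_\mu,\qquad\|Af_\mu\|_{L^2L^2}\lap\kappa_\mu x_\mu,\qquad
\mu^{1/2}\alpha_\mu^*\lesssim\kappa_\mu\lap\theta_\mu^{-1/2}\bar\mu^{-\delta}.
\end{equation}

\begin{lemma}\label{lem:schr}
If $i\partial_tf=-\Delta_Af+F$, then
$\|f_\la\|_{Y_\la}\lesssim\|f_\la(t_0)\|_2+\|F_\la\|_{L^1L^2}+r_\la$, where
\begin{equation}\label{rl}
r_\la\lap\sum_{\mu\gtrsim\la}\bar\mu^{-\delta/3}x_\mu
+\theta_\la\alpha_\la^*\Bigl(\la^{-1/2}\sum_{\mu\le\la}\mu x_\mu+\kappa_\la\|f_{\ll\la}\|_*\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We test the source of $f_\la$ against $v$ with $\|v\|_{Y_\la}=1$. For $\la>\la_0$ the source is
\[
[P_\la,\cL_{A_{\ll\la}}]f+P_\la\cL_{A-A_{\ll\la}}f+P_\la(|A|^2f)+F_\la .
\]
The commutator is an average of $\cL_{\tau_yA_{\ll\la}-A_{\ll\la}}\tau_yf$ over $|y|\lesssim1/\la$, with rapidly decaying weight.
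It thus gains a factor $\nu/\la$ on $A_\nu$. By \eqref{b2}, the terms linear in $A$ with $\mu\simeq\la$ contribute $x_\mu$ times
\[
\sum_{\nu\lesssim\la}\frac\nu\la\alpha_\nu\gamma(\nu,\la)
\le\sum_\nu\bar\nu^{1/2-\delta}\min\Bigl\{\frac\nu{\la^{1/2}\la_0},\nu^{-1/2}\Bigr\}
\lesssim\nu_1^{-\delta}\le\la^{-\delta/3}.
\]
For $\la\le\la_0$ there is no commutator, and the factor is
$\theta_\la\sum_{\nu\lesssim\la}\alpha_\nu\gamma(\nu,\la)\lap\la_0^{-\delta}$.

By \eqref{b3}, the terms linear in $A$ with $\mu\ll\la$ and $\mu\gg\la$ contribute
$\theta_\la\alpha^*_\la\la^{-1/2}\mu x_\mu$ and $\theta_\la\alpha_\mu^*\la\mu^{-1/2}x_\mu\lap\bar\mu^{-\delta}x_\mu$ respectively.
By \eqref{kap}, $|A|^2f_\mu$ with $\mu\gtrsim\la$ contributes $\theta_\la\kappa_\la\kappa_\mu x_\mu\lap\bar\mu^{-\delta}x_\mu$.
In $P_\la(|A|^2f_{\ll\la})$ one factor $A$ has frequency $\gtrsim\la$. Pairing this factor with $f_{\ll\la}$ and the other one with $v$
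gives the last term of \eqref{rl}.
\end{proof}

Next let $B$ be divergence free, of frequency $\nu$, with $\|B\|_W\le1$. By \eqref{b2} and \eqref{b3},
\begin{equation}\label{cur1}
\Bigl|\iint B\cdot\nabla f\,\bar g\Bigr|\lap\sum_{\mu\simeq\la\gtrsim\nu}\gamma(\nu,\la)x_\mu y_\la
+\nu^{-1/2}\sum_{\mu\le\la\simeq\nu}\mu(x_\mu y_\la+x_\la y_\mu).
\end{equation}
In $B\cdot Af\bar g$ one of $A,f,g$ must have frequency $\gtrsim\nu$. Hence \eqref{kap} gives
\begin{equation}\label{cur2}
\Bigl|\iint B\cdot Af\bar g\Bigr|\lap\alpha_\nu^*\|f\|_*\|g\|_*
+\sum_{\mu\gtrsim\nu}\kappa_\mu(x_\mu\|g\|_*+y_\mu\|f\|_*).
\end{equation}
By \eqref{half} and \eqref{duh}, the contribution of $J$ to $\nu\alpha_\nu$ is bounded by the right sides of these inequalities with $f=g=u$.

\begin{lemma}\label{lem:gain}
Let $(s,\sigma)\in\cR$. Let $(u,A)$ solve \textup{(MS-C)} on $I$ and satisfy \eqref{sub}, $\|\phi\|_{L^\infty L^\infty}\le\la_0$ and
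\begin{equation}\label{K}
\|u_\la\|_{Y_\la}\le K\la^{-s},\qquad\alpha_\la\le K\la^{-\sigma}\quad\text{for all }\la.
\end{equation}
Then
\begin{equation}\label{gain}
\|u_\la\|_{Y_\la}\le C\|u_\la(t_0)\|_2+C_K\la_0^{-\eta}\la^{-s-\eta},\qquad
\alpha_\la\le C\|\sA_\la(t_0)\|_2+C_K\la_0^{-\eta}\la^{-\sigma-\eta}.
\end{equation}
The constants, $\eta$, and the required size of $\la_0$ are locally uniform in $(s,\sigma)$. Only $C_K$ depends on $K$.
\end{lemma}

\begin{proof}
Write $a_+=\max\{a,0\}$. We have $\|u\|_*\lap1$ and $\kappa_\la\lap\la^{-1/2+(1-\sigma)_+}$. So \eqref{rl} gives
\[
r_\la\lap\bar\la^{-\delta/3}\la^{-s}+\theta_\la\la^{-\sigma-1/2}\bigl(\la^{(1-s)_+}+\la^{(1-\sigma)_+}\bigr).
\]
The last two exponents of $\la$ are below $-s$, because $\sigma>\max\{1/2,s-1/2,(2s+1)/4\}$. Also
$\theta_\la\la^{-\eta}\le\bar\la^{-\eta}$. For $F=\phi u$ we use Lemma \ref{lem:phi}, and absorb the term $\phi u_\la$ by
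$|I|\,\|\phi\|_\infty\le\la_0^{-1}$. This proves the first estimate.

The right sides of \eqref{cur1} and \eqref{cur2} are
\[
\lap\nu^{1/2-2s}+\nu^{-1/2-s+(1-s)_+}+\nu^{-\sigma}+\nu^{-1/2-s+(1-\sigma)_+}.
\]
All exponents are below $1-\sigma$, because $\sigma<\min\{2s+1/2,s+3/2\}$. Every term contains a factor
$x_\mu\le K\la_0^{-\eta}\mu^{-s+\eta}$, which supplies a negative power of $\la_0$. The term $A$ in \eqref{half} contributes
$O(|I|\nu^{-1}\alpha_\nu)$ to $\alpha_\nu$.
\end{proof}

\begin{proposition}\label{prop:apriori}
Let $(s,\sigma),(s',\sigma')\in\cR$ with $s\le s'$, $\sigma\le\sigma'$. Let $K_0>0$, and let $\la_0$ be large depending on these.
Suppose that a smooth solution satisfies $\la^s\|u_\la(t_0)\|_2+\la^\sigma\|\sA_\la(t_0)\|_2\le K_0$ for all $\la$.
Then it satisfies the hypotheses of Lemma \textup{\ref{lem:gain}} on $[t_0,t_0+\la_0^{-2})$ with $K\simeq K_0$.
Moreover \eqref{gain} holds for $(s',\sigma')$, with a constant depending on the $X^{s',\sigma'}$ norm at $t_0$.
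\end{proposition}

\begin{proof}
For a smooth solution the best $K$ in \eqref{K} is continuous in $t_1$, by \eqref{duh} with $m=0$. It is $O(K_0)$ for $t_1$ near $t_0$.
If $\delta<\sigma-1/2$ and $\la_0$ is large, then \eqref{K} implies the other hypotheses of Lemma \ref{lem:gain}, and \eqref{gain} improves \eqref{K}.
This proves the first claim. The segment from $(s,\sigma)$ to $(s',\sigma')$ lies in $\cR$. We move along it in finitely many steps, applying
\eqref{gain} at each one.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:local}(i)}]
Truncate the data in frequency. By Proposition \ref{prop:apriori}, the resulting smooth solutions satisfy \eqref{gain} uniformly on a
common interval, and each dyadic piece is uniformly Lipschitz in time. A subsequence converges weakly at each time, and locally in
space in $C([0,T];H^{1/2+\eta})$. This suffices to pass to the limit in \eqref{MS}; the tail of the Coulomb integral is controlled by the charge.
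The limit satisfies $\sup_t\|u_\la\|_2\lesssim\|P_\la u_0\|_2+\la^{-s-\eta}$, and similarly for $\sA$. So its Littlewood--Paley series
converges in $C([0,T];X^{s,\sigma})$.
\end{proof}

Part (ii) is proved in \S\ref{sec:cont}, independently of the next section.

\section{Global existence of solutions}

Fix $3/4<s<1$, $T_*>0$, and a smooth solution whose data have norm at most $K$ in $X^{s,s}$. Put $H=-\Delta_A$. For dyadic $k$ define
$w^k=k^2(k^2+H)^{-1}u$ and
\[
\cE_k=\|\nabla_Aw^k\|_2^2+k^2\|u-w^k\|_2^2
+\tfrac12\bigl(\|\nabla\phi(w^k)\|_2^2+\|\partial_tP_{\le k}A\|_2^2+\|\nabla P_{\le k}A\|_2^2\bigr).
\]
The first two terms add up to $k^2\langle u-w^k,u\rangle$, which is the minimum of $\|\nabla_Aw\|_2^2+k^2\|u-w\|_2^2$ over all $w$.
Testing with $w=P_{\le k}u$ gives $\cE_k(0)\le K_1k^{2-2s}$, with $K_1$ depending on $K$. For the Coulomb term we use here
$\|\nabla\phi(w)\|_2^2\lesssim\|w\|_2^3\|w\|_6$ and the diamagnetic bound $\|w\|_6\lesssim\|\nabla_Aw\|_2$.

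\begin{lemma}\label{lem:almost}
Suppose that $\cE_k(t)\le2K_1k^{2-2s}$ for all $k\ge N$ and $0\le t\le T\le T_*$. If $N$ is large depending on $s,K,T_*$, then
\[
|\cE_N(T)-\cE_N(0)|\lesssim N^{2-2s-\eta},\qquad
\|u_\la(t)\|_2+\|\sA_\la(t)\|_2\lesssim N\la^{-s}\quad(0\le t\le T).
\]
\end{lemma}

\begin{proof}
Constants may depend on $s,K,T_*$ but not on $N$. Put $w=w^N$, $z=u-w$, $E=\partial_tA$, and
\begin{gather*}
\delta=s-\tfrac34,\qquad M=N^{1-s}=N^{1/4-\delta},\qquad\la_0=N^{1/2},\\
g_\la=\max\{\la,N\}^{1-s},\qquad c_\la=g_\la/\la,\qquad d_\la=\max\{\la,N\}^{-s}.
\end{gather*}
Note that $M\la_0^{-1/2}=N^{-\delta}$ and $g_\la\le\bar\la^{1/2-2\delta}$.

\Step{1} We begin with bounds at fixed time. The hypothesis gives $\|\sA_\nu\|_2\lesssim c_\nu$; for $\nu=1$ we integrate $\partial_tA$ in time.
It also gives
\[
\|\nabla_Aw\|_2+\|w\|_6\lesssim M,\qquad\|z\|_2\lesssim M/N,\qquad\|w\|_2\lesssim1.
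\]
Split $A=A'+A''$ with $A'=P_{\le N}A$, and $E=E'+E''$ likewise. Then $\|\nabla A'\|_2+\|E'\|_2\lesssim M$ and
\[
\|A''\|_{\dot H^{1/2}}+\|E''\|_{\dot H^{-1/2}}\lesssim MN^{-1/2},\qquad
\|A''\|_{\dot H^{3/4}}+\|E''\|_{\dot H^{-1/4}}\lesssim MN^{-1/4}\le1.
\]
Apply the H\"older and Bernstein inequalities to $\Delta w=\Div\nabla_Aw+iA\cdot\nabla_Aw-|A|^2w$. This gives
$\|w_\mu\|_2\lesssim M\mu^{-2}(\mu+M^2)$. For $\mu>N$ we use the same argument with $k=\mu$ in place of $N$. It follows that
\begin{equation}\label{fixed}
\|u_\mu\|_2\lesssim\min\{1,c_\mu(1+M^2/\mu)\}\lesssim M^{1/2}c_\mu,\qquad\|z_\mu\|_2\lesssim d_\mu .
\end{equation}
This proves the second assertion of the lemma. We also get
\[
\|u\|_{\dot H^{1/2}}^2\lesssim M^{3/2},\qquad\|z\|_3\lesssim MN^{-1/2},\qquad\|P_{\le\la_0}u\|_\infty\lesssim\la_0^{1/2}M,
\]
the last bound from $\|w\|_6$ and $\|z\|_2$.

Next, $\|\nabla w\|_2\lesssim M+\|A'\|_6\|w\|_3+\|A''\|_3\|w\|_6\lesssim M^{3/2}$. So
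$\|w\|_\infty+\|\nabla w\|_3\lesssim M^{3/4}\|\Delta w\|_2^{1/2}$. From $Hw=N^2z$ and $\|A''\|_4\lesssim1$ we obtain
\[
\|\Delta w\|_2\lesssim NM+M^{7/4}\|\Delta w\|_2^{1/2}+MN^{-1/2}\|\Delta w\|_2+M^3 .
\]
Hence $\|\Delta w\|_2\lesssim NM$ and $\|w\|_\infty+\|\nabla w\|_3\lesssim N^{1/2}M^{5/4}$.

\Step{2} Differentiating $(N^2+H)w=N^2u$ in time gives
\[
i\partial_tw=(H+\phi)w+F,\qquad(N^2+H)F=[\phi,H]w+2E\cdot\nabla_Aw,
\]
where $\phi=\phi(u)$. Put $\|\psi\|_{(N)}=\|\nabla\psi\|_2+N\|\psi\|_2$. By Step 1 this norm is equivalent to
$\|\nabla_A\psi\|_2+N\|\psi\|_2$. We claim
\begin{equation}\label{F}
\|F\|_{(N)}\lesssim M^2N^{1/2}.
\end{equation}
Test the equation for $F$ against $\psi$ with $\|\psi\|_{(N)}=1$. The commutator gives $O(\|\nabla\phi\|_3M)=O(M^{5/2})$.
The part $E'$ gives $\|E'\|_3\|\nabla_Aw\|_2\|\psi\|_6\lesssim N^{1/2}M^2$.
For $E''$ we use the product law $\dot H^a\cdot\dot H^b\subset\dot H^{a+b-3/2}$, valid for $a,b<3/2$ and $a+b>0$. It gives
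$\|\bar\psi\nabla w\|_{\dot H^{1/2}}\lesssim NM$. Since $\|w\bar\psi\|_{(N)}\lesssim N^{1/2}M^{5/4}$, it also gives
\[
\|Aw\bar\psi\|_{\dot H^{1/4}}\lesssim\|A'\|_{\dot H^1}\|w\bar\psi\|_{\dot H^{3/4}}+\|A''\|_{\dot H^{3/4}}\|w\bar\psi\|_{\dot H^1}
\lesssim N^{1/2}M^{5/4}.
\]
Pairing these with $E''$ in $\dot H^{-1/2}$ and $\dot H^{-1/4}$ respectively proves \eqref{F}.

\Step{3} Let $I\subset[0,T]$ with $|I|\le1/N=\la_0^{-2}$. We claim
\begin{equation}\label{step}
\alpha_\nu\lesssim c_\nu,\qquad\|u_\mu\|_{Y_\mu}\lesssim\hat c_\mu:=\min\{1,c_\mu/\theta_\mu\},\qquad\|z_\mu\|_{Y_\mu}\lesssim d_\mu .
\end{equation}
By \eqref{fixed} the corresponding $L^2$ bounds hold at the left endpoint. By continuity we may assume \eqref{step} with large constants,
provided we show that the sources are smaller by a factor $N^{-\eta}$. Under this assumption \eqref{sub} holds, and
$\kappa_\mu\lap g_\mu\mu^{-1/2}$. For $f=u$ we have $x_\mu\lesssim\min\{\theta_\mu,c_\mu\}$. Moreover
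\[
\|u\|_*\lap|I|^{1/2}\|P_{\le\la_0}u\|_{L^\infty L^\infty}+\sum_{\mu\gtrsim\la_0}\mu^{1/2}c_\mu\lap N^{-\delta},
\qquad\|z\|_*\lap MN^{-1/2}.
\]

For $u$, \eqref{rl} gives
$r_\la\lap\bar\la^{-\delta/3}\hat c_\la+\theta_\la^{1/2}c_\la\bar\la^{-2\delta}\lap\bar\la^{-\delta/3}\hat c_\la$.
By \eqref{phi1} and \eqref{fixed}, the source $\phi u$ contributes $O(N^{-1}M^2\hat c_\la\log N)$.

The function $z$ solves $i\partial_tz=(H+\phi)z-F$. Here $\sum_{\mu\le\la}\mu d_\mu\lesssim\la d_\la$ and
$\alpha_\la^*\|z_{\ll\la}\|_*\lap\la^{-1/2}g_\la d_\la$. So \eqref{rl} gives $r_\la\lap\bar\la^{-\delta/3}d_\la$.
By \eqref{phi1} and \eqref{F}, the other sources contribute $O((N^{-1}M^{3/2}\log N+MN^{-1/2})d_\la)$.

For $A$ we use \eqref{cur1}, \eqref{cur2} and $\gamma\le\la$. We have $\la x_\la^2\lesssim M^{3/2}\la_0^{-1/2}$ for $\la\le\la_0$, and
$\la x_\la^2\lesssim g_\la^2/\la$ for $\la>\la_0$. The other three terms are $\lap\bar\nu^{-1/2}g_\nu$, $N^{-2\delta}g_\nu/\nu$ and
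$\bar\nu^{-\delta}$. So $J$ contributes $\lap\bar\nu^{-\eta}g_\nu$ to $\nu\alpha_\nu$, and the term $A$ in \eqref{half} contributes $O(g_\nu/N)$.
This proves \eqref{step}.

\Step{4} We compute the time derivative of $\cE_N$. Since $H$ commutes with its resolvent,
\[
\frac d{dt}N^2\langle u-w,u\rangle=\langle(\partial_tH)w,w\rangle-\langle i[H,\phi]w,w\rangle=-\int(E+\nabla\phi)\cdot J(w)\,dx.
\]
Put $E^\flat=P_{\le N}^2E$ and $E^\sharp=E-E^\flat$. We use the Maxwell equation, $\Div E=0$, and
$\partial_t|w|^2=-\Div J(w)+2\im(F\bar w)$. This gives
\begin{align*}
\frac{d\cE_N}{dt}&=2\im\int E^\flat\cdot\bar z\,\nabla_A(u+w)\,dx-\int E^\sharp\cdot J(w)\,dx\\
&\quad+\int\nabla(\phi(w)-\phi(u))\cdot J(w)\,dx+2\im\int\phi(w)F\bar w\,dx.
\end{align*}
We have $\||u|^2-|w|^2\|_{3/2}\lesssim M^2/N$, $\|J(w)\|_{3/2}\lesssim M^2$ and $\|\phi(w)\|_\infty\lesssim M^{3/2}$.
By \eqref{F}, the second line is therefore $O(M^4/N+M^{7/2}N^{-1/2})=O(M^2N^{-1/8})$.

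We integrate the first line over $I$, using $\|E_\nu\|_W\lesssim g_\nu$.
In the first integral $\nu\lesssim N$. We apply \eqref{cur1} with $f=u+w$ and $g=z$, so that
$x_\mu\lesssim c_\mu$ and $y_\mu\lesssim\theta_\mu d_\mu$. Since $\theta_\la\gamma(\nu,\la)\lesssim\la\la_0^{-1/2}$ and
$\theta_\nu\nu^{-1/2}\le\la_0^{-1/2}$, the part without $A$ is
\[
\lap M\la_0^{-1/2}\sum_\la g_\la d_\la\lap N^{-\delta}M^2/N .
\]
The part with $A$ is at most
\[
\|E^\flat(u+w)\|_{L^2L^2}\|Az\|_{L^2L^2}\lap M\,N^{-\delta}\sum_\mu\kappa_\mu\theta_\mu d_\mu\lap N^{-2\delta}M^2/N .
\]
In the second integral $\nu\gtrsim N$. Then \eqref{cur1} and \eqref{cur2} with $f=g=w$ give
\[
\sum_{\nu\gtrsim N}g_\nu\bigl(g_\nu^2\nu^{-3/2}+N^{-\delta}c_\nu\bigr)\lap N^{-\delta}M^2/N .
\]
Adding over $O(N)$ intervals $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:global}}]
Apply the above with an exponent $s_0\in(3/4,\min\{s,\sigma,1\})$. The hypothesis of Lemma \ref{lem:almost} persists when $N$ is replaced by any
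$k\ge N$. For large $N$ it therefore implies $\cE_k\le\frac32K_1k^{2-2s_0}$ for all $k\ge N$.
For a smooth solution $\cE_k$ is bounded uniformly in $k$, so $\sup_{k\ge N}k^{2s_0-2}\cE_k(t)$ is continuous in $t$.
Hence the hypothesis holds on all of $[0,T_*]$. This gives $\|u_\la\|_2+\|\sA_\la\|_2\le C\la^{-s_0}$ there, with $C$ depending only on $T_*$ and the
size of the data.

Now apply Proposition \ref{prop:apriori}, with the pairs $(s_0,s_0)$ and $(s,\sigma)$, on finitely many intervals of equal length. It bounds
smooth solutions in $X^{s,\sigma}$ on $[0,T_*]$, uniformly for data in a ball. Since \eqref{uniq} holds, we can iterate
Theorem \ref{thm:local} up to $T_*$.
\end{proof}

\section{Continuous dependence on initial data}\label{sec:cont}

\begin{lemma}\label{lem:diff}
Let $(s,\sigma)\in\cR$ satisfy \eqref{uniq}. Let two solutions $(u,A)$ and $(u',A')$ satisfy the hypotheses of
Lemma \textup{\ref{lem:gain}}, with $\la_0$ large depending on $K$. Then their difference in $L^\infty(I;X^{0,1/2})$ is bounded by a constant times their
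difference at $t_0$ in $X^{0,1/2}$.
\end{lemma}

\begin{proof}
We use \eqref{b4}. If $\sigma\ge2$, then $s>3/4$ and we use it with $\sigma$ replaced by $1$. In either case the right side of \eqref{b4} is at most
$\nu^{1/2}\la^{s-\eta}$. Put $f=u-u'$ and $B=A-A'$. With $Y_\la$ built from $A$, let
\[
\mathcal{D}_1^2=\sum_\la\|f_\la\|_{Y_\la}^2,\qquad\mathcal{D}_2^2=\sum_\la\la\|\sA_\la-\sA'_\la\|_W^2,\qquad
\mathcal{D}=\mathcal{D}_1+\mathcal{D}_2 .
\]
Since $\sigma>1/2$, $\mathcal{D}_2$ is finite. We have
\[
i\partial_tf=-\Delta_Af+G+(\phi(u)u-\phi(u')u'),\qquad G=\cL_Bu'+B\cdot(A+A')u'.
\]
Test $P_\la G$ against an element of the unit ball of $Y_\la$, measuring $u'$ in its own spaces. By \eqref{b4}, \eqref{b3} and \eqref{kap}, the result is
\[
\lap\theta_\la\mathcal{D}_2\Bigl(\la^{-\eta}+\sum_\mu\frac{\min\{\mu,\la\}}{\max\{\mu,\la\}}\mu^{-s}\Bigr)
+\mathcal{D}_2\bar\la^{-\delta}\lap\bar\la^{-\eta}\mathcal{D}_2 .
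\]
Now $u'$ solves $i\partial_tu'=-\Delta_Au'-G+\phi(u')u'$. The proof of Lemma \ref{lem:schr}, with $u'$ measured in its own spaces, therefore gives
$\|u_\la'\|_{Y_\la}\lesssim\la^{-\eta}$ in the space built from $A$. So $\mathcal{D}_1$ is finite too.

For $f$ we have $x_\mu\le\theta_\mu\mathcal{D}$, so \eqref{rl} and \eqref{kap} give $r_\la\lap\bar\la^{-\delta/3}\mathcal{D}$.
Summing in $\ell^2$ and using \eqref{phi2}, we get $\mathcal{D}_1\lesssim\|f(t_0)\|_2+C_K\la_0^{-\eta}\mathcal{D}$.

The difference of the currents is $2\im(\bar f\nabla_Au+\bar u'\nabla_Af)-2B|u'|^2$. Test it against a divergence free wave of frequency $\nu$ and
norm $1$. By \eqref{cur1}, with \eqref{b4} in place of \eqref{b2}, the terms with a derivative are
$\lap\la_0^{-\eta}\nu^{1/2-\eta}\mathcal{D}$. The others are bounded by
\[
(\|u\|_*+\|u'\|_*)\|Af\|_{L^2L^2}+\|u'\|_*^2\,\mathcal{D}_2\lap\la_0^{-\eta}\mathcal{D}.
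\]
Hence $\mathcal{D}_2\lesssim\|(\sA-\sA')(t_0)\|_{H^{1/2}}+C_K\la_0^{-\eta}\mathcal{D}$. For large $\la_0$ we can absorb $\mathcal{D}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:local}(ii)}]
Let smooth data converge in $X^{s,\sigma}$ to a point of $\mathcal{B}$. By Proposition \ref{prop:apriori} and Lemma \ref{lem:diff}, the solutions form a
Cauchy sequence in $C([0,T];X^{0,1/2})$. By \eqref{gain}, their high frequency tails are uniformly small in $C([0,T];X^{s,\sigma})$.
So they converge in that space to a solution, and the limit does not depend on the approximating sequence.
Smooth data are dense, so a diagonal argument shows that this extension is continuous. It is unique for the same reason.
The Lipschitz bound passes to the limit.
\end{proof}

\section{Uniqueness of weak solutions}

\begin{proof}[Proof of Theorem \textup{\ref{thm:weak}}]
We may assume $5/6<s<1$. Let $(u,A,\partial_tA)\in L^\infty(0,T;X^{s,s})$ be a solution. Its dyadic pieces are Lipschitz in time.
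Let $I\subset[0,T]$ with $|I|\le\la_0^{-2}$. The constants below do not depend on $I$ or $\la_0$.

By the product law and Bernstein's inequality, $J_\la$ and the source of $u_\la$ in the equation defining $Y_\la$ are $O(\la^{5/2-2s})$ in $L^\infty L^2$.
Suppose a function is $O(a)$ in $L^\infty L^2$ and its source is $O(b)$ there, with $b\ge a$. Cutting $I$ into about $b/a$ intervals and using
Lemma \ref{lem:U2}, we see that its adapted norm is $O((ab)^{1/2})$. Thus
\[
\alpha_\nu\lesssim\nu^{-\sigma_1},\quad\sigma_1=\tfrac{3s}2-\tfrac34>\tfrac12,\qquad
\|u_\la\|_{Y_\la}\lesssim\la^{-s_1},\quad s_1=\tfrac{3s}2-\tfrac54>0 .
\]
In particular \eqref{sub} holds for large $\la_0$.

By \eqref{phi1}, $\|P_\la(\phi u)\|_2\lesssim\la^{-s}$. If $\|u_\la\|_{Y_\la}\lesssim\la^{-p}$ with $0<p<1$, then \eqref{rl} gives
\[
r_\la\lap\bar\la^{-\delta/3}\la^{-p}+\theta_\la\bigl(\la^{1/2-\sigma_1-p}+\la^{1/2-2\sigma_1+(1/2-p)_+}\bigr).
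\]
Fix $s_2$ with $1/2<s_2<\min\{s,2\sigma_1-1/2\}$. As long as $p\le s_2$, Lemma \ref{lem:schr} raises $p$ by a fixed amount.
After finitely many steps we have \eqref{K} for $(s_2,\sigma_1)\in\cR$. Applying Lemma \ref{lem:gain} finitely many times along the segment to $(s,s)$
then gives \eqref{K} for $(s,s)$.

This pair satisfies \eqref{uniq}. So Lemma \ref{lem:diff} applies to any two such solutions, on intervals of a fixed length.
Finitely many of these intervals cover $[0,T]$.
\end{proof}

\end{document}
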